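\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[A short proof of the nodal lower bound]{Nodal sets of Laplace eigenfunctions: a short proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Logunov proved that a harmonic function vanishing at the center of a ball has a zero set whose $(n-1)$-dimensional measure is bounded below independently of the function. He deduced the lower bound $c\sqrt\lambda$ for the nodal volume of Laplace eigenfunctions on smooth manifolds. We give a short proof of both theorems. It uses only the Harnack inequality, interior elliptic estimates and the almost monotonicity of the frequency.
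\end{abstract}
\maketitle

\section{Introduction}

Fix a smooth Riemannian manifold $M$ of dimension $n\ge2$ and a geodesic ball $B$ of radius $1$ centered at an interior point of $M$. We write $Z_u$ for the zero set of a real function $u$, and $\HH^{k}$ for the $k$-dimensional Hausdorff measure. The following two theorems are due to Logunov \cite{L2}.

\begin{theorem}\label{Yau}
There are positive constants $c=c(M,B)$ and $\lambda_0=\lambda_0(M,B)$ such that every solution of $\Delta u+\lambda u=0$ in $B$ with $\lambda>\lambda_0$ satisfies
$$\HH^{n-1}(Z_u\cap B)\ge c\sqrt\lambda .$$
\end{theorem}

\begin{theorem}\label{Nad}
There is a positive constant $c=c(M,B)$ such that every harmonic function $h$ in $B$ with a zero at the center of $B$ satisfies
$$\HH^{n-1}(Z_h\cap B)\ge c .$$
\end{theorem}

For $M=\R^n$, Theorem \ref{Nad} was conjectured by Nadirashvili \cite{N}. Theorem \ref{Yau} follows from a scaled version of Theorem \ref{Nad}, applied to the harmonic function $u(x)e^{\sqrt\lambda s}$ on $B\times\R$.

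Yau \cite{Y} asked whether the nodal volume of an eigenfunction on a closed manifold is comparable to $\sqrt\lambda$. Donnelly and Fefferman \cite{DF} proved this for real-analytic metrics. For smooth metrics the lower bound was obtained by Br\"uning \cite{B} on surfaces, and with weaker exponents in higher dimensions by Colding and Minicozzi \cite{CM} and by Sogge and Zelditch \cite{SZ}, before it was settled in \cite{L2}.

The proof in \cite{L2} depends on a theorem from \cite{L1} that counts cubes with large doubling index. That theorem rests on the simplex and hyperplane lemmas and on propagation of smallness from Cauchy data, and it has to be iterated over many scales. In $\R^n$, Logunov, Priya and Sartori \cite{LPS} later found a lower bound almost linear in the doubling index, and Wang \cite{W} found the linear one. Wang also gave a second proof of Nadirashvili's conjecture \cite[Appendix A]{W}, which is the work closest to ours. It uses holomorphic extension along lines, a compactness lemma for logarithms of holomorphic functions and the stable ball lemma of \cite{LPS}. It is confined to Euclidean harmonic functions, so it does not give Theorems \ref{Yau} and \ref{Nad} on a smooth manifold.

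The proof below needs none of these tools. Its main step, Proposition \ref{main}, bounds the doubling index of a solution whose zero set has $t$-neighborhoods of volume $O(t)$. Informally, the reason is as follows. Suppose that $\log|u|$ increases by $S$, and look at the very small scale $r=4^{-\sqrt S}$. There are $\sqrt S$ dyadic scales between $r$ and $\sqrt r$, so monotonicity bounds the doubling index at scale $r$ by $C\sqrt S$ wherever $u$ is not small. A typical segment comes $r$-close to $Z_u$ a bounded number of times, and each passage accounts for growth at most $C\sqrt S$. By the Harnack inequality, the rest of the segment accounts for at most $C\log(1/r)\le C\sqrt S$. The total is much less than $S$.

Several ideas are borrowed. The choice of a ball of almost minimal nodal density comes from \cite[Section 7]{L2}. Following the growth along parallel segments that start near a maximum point is a form of the tunnel construction in \cite[Sections 4 and 6]{L2}. In \cite{W} a ball of almost minimal density is combined with a weighted maximum (of the frequency) and with integral bounds for $\nabla\log|u|$. What we add is the passage to an exponentially small scale, where the pigeonhole principle replaces both the combinatorics of \cite{L1,L2} and the complex analysis of \cite{W}.

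\section{Almost monotonicity of the doubling index}

This section collects the classical facts that we need. We work in $\R^n$, with Euclidean balls $B(x,t)$ and $B_t=B(0,t)$. Lebesgue measure is denoted by $|\cdot|$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the dimension.

Call a symmetric matrix function $A$ \emph{admissible} if
$$\|A(x)-I\|\le \tfrac1{100},\qquad \|A(x)-A(y)\|\le|x-y|.$$
By a \emph{solution} we mean a function $u\not\equiv0$ that satisfies $\dv(A\nabla u)=0$, with $A$ admissible, in an open ball containing $\overline{B_2}$. A solution is $C^1$, and it does not vanish identically on any open set \cite{GL}. If $B(z,t)\subset B_2$, then $x\mapsto u(z+tx/2)$ is again a solution; we call this \emph{rescaling}. Put
$$m(x,t)=\log\sup_{B(x,t)}|u|,\qquad N(x,t)=m(x,2t)-m(x,t).$$
The number $N(x,t)\ge0$ is the \emph{doubling index}.

For $B(x,t)\subset B_2$ we have the interior estimates
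\begin{equation}\label{eq:int}
\sup_{B(x,0.99t)}u^2\le Ct^{-n}\int_{B(x,t)}u^2,\qquad |\nabla u(x)|\le \frac Ct\sup_{B(x,t)}|u|,
\end{equation}
and the Harnack inequality: if $u\ge0$ in $B(x,t)$, then $\sup u\le C\inf u$ on $B(x,2t/3)$. See \cite[Chapter 8]{GT}. Define
$$d(x)=\min\{1,\dist(x,Z_u)\}.$$
If $x\in B_1\setminus Z_u$, then $u$ has constant sign in $B(x,d(x))\subset B_2$. Hence
\begin{equation}\label{eq:harnack}
m\big(x,d(x)/2\big)\le\log|u(x)|+C,\qquad \big|\nabla\log|u|(x)\big|\le \frac{C}{d(x)} .
\end{equation}

We also use the monotonicity formula of Garofalo and Lin \cite{GL}, in the form proved in \cite[Section 2.1]{LM}. Let $v\not\equiv0$ solve $\dv(\tilde A\nabla v)=0$ in $B_R$, $R\le2$, where $\tilde A$ is symmetric, uniformly elliptic and Lipschitz, and $\tilde A(0)=I$. For $0<\tau<R$ set
$$H(\tau)=\tau^{1-n}\int_{\partial B_\tau}\frac{(\tilde A\xi,\xi)}{|\xi|^2}\,v^2,\qquad
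\beta(\tau)=\frac{\tau^{2-n}}{H(\tau)}\int_{B_\tau}(\tilde A\nabla v,\nabla v).$$
Then $H>0$,
\begin{equation}\label{eq:GL}
\Big|\frac{H'(\tau)}{H(\tau)}-\frac{2\beta(\tau)}{\tau}\Big|\le C,\quad\text{and}\quad e^{C\tau}\beta(\tau)\ \text{is non-decreasing}.
\end{equation}
Here $C$ depends only on $n$ and on the ellipticity and Lipschitz constants. The next lemma is the standard translation of this fact to supremum norms.

\begin{lemma}\label{mono}
If $B(x,2s)\subset B_2$ and $0<t\le s/2$, then
$$N(x,t)\le C\big(N(x,s)+1\big).$$
\end{lemma}

\begin{proof}
Since $\|A(x)^{\pm1/2}\|\le1.01$, we can apply \eqref{eq:GL} to $v(\xi)=u(x+A(x)^{1/2}\xi)$ in $B_{1.9s}$, with dimensional constants. As $\beta\ge0$, we have $H(\tau)\le CH(\tau')$ for $\tau\le\tau'$. Together with \eqref{eq:int} this gives
$$\log H(0.9\tau)-C\le 2m(x,\tau)\le\log H(1.1\tau)+C,$$
the left inequality for $\tau\le 2s$ and the right one for $\tau\le s$. Integrating \eqref{eq:GL} and using $2.2t\le1.1s$, we obtain
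\begin{align*}
2N(x,t)&\le\log\frac{H(2.2t)}{H(0.9t)}+C\le C\beta(1.1s)+C,\\
2N(x,s)&\ge\log\frac{H(1.8s)}{H(1.1s)}-C\ge c\,\beta(1.1s)-C.\qedhere
\end{align*}
\end{proof}

\section{Two lemmas on zero sets}

The first lemma is the well-known lower bound that deteriorates as the doubling index grows.

\begin{lemma}\label{naive}
If $u$ is a solution, $u(z)=0$ and $B(z,2t)\subset B_2$, then
$$\HH^{n-1}\big(Z_u\cap B(z,2t)\big)\ge c\,t^{n-1}e^{-(n-1)N(z,t)}.$$
\end{lemma}

\begin{proof}
Rescale so that $z=0$ and $t=1$, and write $N=N(0,1)$. Multiplying $u$ by a constant, we may assume $\sup_{B_1}|u|=u(p)=1$ with $|p|\le1$. Let $q$ be a minimum point of $u$ in $\overline{B_{3/2}}$. The Harnack inequality for $u-u(q)$ gives $1-u(q)\le C(u(0)-u(q))$, so $u(q)\le-c$.

By \eqref{eq:int}, $|\nabla u|\le Ce^{N}$ in $B_{7/4}$. Hence $u(p+\xi)>0>u(q+\xi)$ for $|\xi|<ce^{-N}$, and each segment $[p+\xi,q+\xi]$ meets $Z_u$. The orthogonal projection of $Z_u\cap B_2$ onto $(p-q)^\perp$ therefore contains an $(n-1)$-dimensional ball of radius $ce^{-N}$. Projections do not increase $\HH^{n-1}$.
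\end{proof}

The second lemma says that a lower bound for the nodal volume in all balls controls the neighborhoods of the zero set.

\begin{lemma}\label{tube}
Let $u$ be a solution and $\theta>0$. Suppose that $\HH^{n-1}(Z_u\cap B(z,t))\ge\theta t^{n-1}$ whenever $z\in Z_u$ and $B(z,t)\subset B_2$. Then
$$|\{x\in B_1: d(x)\le t\}|\le C\,t\,\frac{\HH^{n-1}(Z_u\cap B_2)}{\theta},\qquad 0<t\le\tfrac12 .$$
\end{lemma}

\begin{proof}
Let $\nu$ be the restriction of $\HH^{n-1}$ to $Z_u\cap B_2$; we may assume it is finite. Denote the set on the left by $E$. For $x\in E$, the ball $B(x,2t)\subset B_2$ contains a ball of radius $t$ centered on $Z_u$. By Fubini's theorem,
\[\theta t^{n-1}|E|\le\int_{\R^n}\nu\big(B(x,2t)\big)\,dx=|B_{2t}|\,\nu(B_2).\qedhere\]
\end{proof}

\section{Growth of a solution with a thin zero set}

\begin{prop}\label{main}
Let $u$ be a solution and $K\ge1$. Suppose that
\begin{equation}\label{eq:thin}
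|\{x\in B_1: d(x)\le t\}|\le Kt,\qquad 0<t\le\tfrac12 .
\end{equation}
Then $N(0,1/4)\le CK^4$.
\end{prop}

\begin{proof}
Normalize $u$ by $\sup_{B_{1/4}}|u|=1$. Let $x_0$ be a maximum point of
$$(1-|x|)^{8n}\log^+|u(x)|$$
in $\overline{B_1}$, and put $\delta=1-|x_0|$, $S=\log^+|u(x_0)|$. Then
$$N(0,1/4)=m(0,1/2)\le2^{8n}\delta^{8n}S .$$
So it suffices to prove $S\le CK^4$, and we may assume that $\delta^{8n}S\ge1$ and $S\ge C_0K^4$, where $C_0$ is a large dimensional constant.

Set $\rho=S^{-1/(4n)}$, so that $\delta\ge\sqrt\rho$. If $|x|\le|x_0|+3\rho$, then $1-|x|\ge\delta(1-3\sqrt\rho)>0$. Thus such points lie in $B_1$, and by the choice of $x_0$,
\begin{equation}\label{eq:upper}
\log|u(x)|\le S+C\sqrt\rho\,S\le2S\qquad\text{for }|x|\le|x_0|+3\rho .
\end{equation}
Define
$$k=\lceil\sqrt S\,\rceil,\qquad r=4^{-k},\qquad f(x)=\max\{m(x,r),0\}.$$
Since $S$ is large, $2^{k+1}r\le\rho\le1/8$. We will show that
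\begin{equation}\label{eq:two}
cS^{3/4}\le\int_{B(x_0,\rho)}f\le CKS^{1/2},
\end{equation}
which gives $S\le CK^4$.

\medskip
\noindent\textbf{Step 1. Behavior near the weighted maximum.}
By \eqref{eq:thin}, the points of $B(x_0,\rho)$ with $d\le1/S$ have measure at most $K/S$. This is less than half of $|B_\rho|=|B_1|S^{-1/4}$. Let $y$ be any other point of $B(x_0,\rho)$.

Since $x_0\in B(y,\rho)$, we have $m(y,\rho)\ge S$, and \eqref{eq:upper} gives $N(y,\rho)\le C\sqrt\rho\,S$. Take $\ell=\lceil\log_2S\rceil$. By Lemma \ref{mono},
$$m(y,2^{-\ell}\rho)=m(y,\rho)-\sum_{j=1}^{\ell}N(y,2^{-j}\rho)\ge S-CS^{1-1/(8n)}\log S .$$
As $2^{-\ell}\rho\le d(y)/2$, the first inequality in \eqref{eq:harnack} yields $f(y)\ge\log|u(y)|\ge S/2$. This holds on at least half of $B(x_0,\rho)$, and the lower bound in \eqref{eq:two} follows.

\medskip
\noindent\textbf{Step 2. Growth over a distance $r$.}
For $x\in B_1$ put
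$$\psi(x)=\begin{cases}r/d(x),& d(x)>4r,\\ k,& d(x)\le4r.\end{cases}$$
We claim that
\begin{equation}\label{eq:step}
f(x')-f(x)\le C\psi(x)\qquad\text{if }|x|\le|x_0|+\rho\text{ and }|x'-x|\le r .
\end{equation}
We may assume $f(x')>0$. Then $0<f(x')\le m(x,2r)$, so $f(x')-f(x)\le N(x,r)$.

If $d(x)>4r$, then $d\ge d(x)/2$ in $B(x,2r)$. The second inequality in \eqref{eq:harnack} gives $N(x,r)\le Cr/d(x)$.

If $d(x)\le4r$, we use $m(x,2r)>0$ and \eqref{eq:upper}:
$$\sum_{j=1}^kN(x,2^jr)=m(x,2^{k+1}r)-m(x,2r)\le2S\le2k^2 .$$
One of the $k$ terms is at most $2k$, so $N(x,r)\le Ck$ by Lemma \ref{mono}. This proves \eqref{eq:step}.

\medskip
\noindent\textbf{Step 3. Growth along parallel segments.}
We first integrate $\psi$ over $B_1$, using \eqref{eq:thin}. The set $\{d\le4r\}$ contributes at most $4Kkr$, and the set $\{d>1/2\}$ at most $2r|B_1|$. The rest is covered by the $2k$ layers $\{t/2<d\le t\}$ with $t=2^{-1},\dots,2^{-2k}$, and each of them contributes at most $2Kr$. Hence
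$$\int_{B_1}\psi\le CKkr .$$

For $y\in B(x_0,\rho)$, consider the points $y-jrx_0$, $j=0,1,\dots,1/r$. They lie in the ball of radius $|x_0|+\rho$ about the origin, and consecutive ones are at most $r$ apart. The last point $y-x_0$ belongs to $B_\rho$, where $f=0$ by our normalization. Summing \eqref{eq:step}, we get
$$f(y)\le C\sum_{j=1}^{1/r}\psi(y-jrx_0).$$
Integration in $y$ gives
$$\int_{B(x_0,\rho)}f\le\frac Cr\int_{B_1}\psi\le CKk,$$
which is the upper bound in \eqref{eq:two}.
\end{proof}

\section{The uniform bound for the nodal volume}\label{sec:vol}

We now prove the scaled version of Theorem \ref{Nad}. For $A=I$ it is Nadirashvili's conjecture.

\begin{theorem}\label{local}
There is $c=c(n)>0$ such that for every solution $u$ and every ball $B(z,t)\subset B_2$ with $u(z)=0$,
$$\HH^{n-1}\big(Z_u\cap B(z,t)\big)\ge c\,t^{n-1}.$$
\end{theorem}

\begin{proof}
By rescaling, it is enough to show that $\HH^{n-1}(Z_u\cap B_1)\ge c$ when $u(0)=0$. Assume this measure is finite, and let
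$$\theta=\inf\Big\{\frac{\HH^{n-1}(Z_u\cap B(z,t))}{t^{n-1}}:\ z\in Z_u,\ B(z,t)\subset B_1\Big\}.$$
We must show that $\theta\ge c$.

First, $\theta>0$. Indeed, $N(z,1/2)$ is continuous in $z$, hence bounded on $\overline{B_1}$. By Lemma \ref{mono}, the numbers $N(z,t/4)$ with $B(z,t)\subset B_1$ are bounded by a constant depending on $u$, and Lemma \ref{naive} applies to $B(z,t/2)$.

We can therefore choose a ball $B(z,t)$ for which the ratio above is at most $2\theta$. Put $v(x)=u(z+tx/2)$. Then $v(0)=0$ and
$$\HH^{n-1}(Z_v\cap B_2)\le2^n\theta .$$
The ratios defining $\theta$ are scale invariant, so $v$ satisfies the hypothesis of Lemma \ref{tube} with this same $\theta$. In the conclusion of that lemma $\theta$ cancels, and $v$ satisfies \eqref{eq:thin} with $K$ depending only on $n$. By Proposition \ref{main}, the doubling index $N(0,1/4)$ of $v$ is at most $C$. Lemma \ref{naive} now gives
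\[2^n\theta\ge\HH^{n-1}(Z_v\cap B_{1/2})\ge c.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Nad}]
Let $O$ be the center of $B$ and $g$ the metric. For small $\kappa>0$ use the chart $x\mapsto\exp_O(\kappa x)$, $x\in B_3$, and let $G(x)$ be the matrix of $\kappa^{-2}g$ in this chart. With $w=\sqrt{\det G}$ and $A=wG^{-1}$,
$$\Delta=\kappa^{-2}w^{-1}\dv(A\nabla\,\cdot\,).$$
As $\kappa\to0$, $G$ tends to $I$ in $C^1(B_3)$. Fix $\kappa=\kappa(M,B)$ so small that the chart is bi-Lipschitz, its image lies in $B$, and both $A$ and the block matrix $\diag(A,w)$ are admissible. Riemannian and Euclidean Hausdorff measures are then comparable, with constants depending on $M$ and $B$. If $h\equiv0$ in the chart, its zero set has infinite measure. Otherwise $h$ is a solution with $h(0)=0$, and Theorem \ref{local} applies.
\end{proof}

\begin{remark}
If $u(0)=0$, Theorem \ref{local} and Lemma \ref{tube} give \eqref{eq:thin} with $K=C\HH^{n-1}(Z_u\cap B_2)\ge1$. Proposition \ref{main} then yields
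$$\HH^{n-1}(Z_u\cap B_2)\ge c\,N(0,1/4)^{1/4}.$$
This improves the subpolynomial bound at the end of \cite[Section 7]{L2}. For Euclidean harmonic functions, stronger bounds are proved in \cite{LPS,W}.
\end{remark}

\section{From harmonic functions to eigenfunctions}

\begin{proof}[Proof of Theorem \ref{Yau}]
We use the chart of Section \ref{sec:vol}, and may assume $u\not\equiv0$ there. With $\mu=\kappa\sqrt\lambda$, the equation reads $\dv(A\nabla u)+\mu^2wu=0$. Therefore
$$U(x,s)=u(x)e^{\mu s}$$
is a solution in dimension $n+1$, with coefficient matrix $\diag(A,w)$. Write $B'_t$ for the ball of radius $t$ about the origin in $\R^{n+1}$.

Away from $Z_U$ we have $\partial_s\log|U|=\mu$. By \eqref{eq:harnack}, the function $d$ associated with $U$ satisfies $d\le C/\mu$ throughout $B_1'$. Choose $\lambda_0$ so that $C/\mu\le1/2$ for $\lambda>\lambda_0$. By Theorem \ref{local}, Lemma \ref{tube} applies to $U$ with $\theta=c$. Taking $t=C/\mu$ in it, we obtain
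$$\HH^{n}(Z_U\cap B_2')\ge c\mu .$$
Finally, $Z_U=Z_u\times\R$, so
\begin{equation}\label{eq:prod}
\HH^{n}(Z_U\cap B_2')\le C\,\HH^{n-1}(Z_u\cap B_2).
\end{equation}
To see this, note that the product of $[-2,2]$ with a set of diameter at most $\varepsilon<1$ is covered by $C/\varepsilon$ sets of diameter at most $2\varepsilon$. The last two displays prove the theorem.
\end{proof}

On a closed manifold the bound $\HH^{n-1}(Z_u)\ge c\sqrt\lambda$ holds for all eigenfunctions. Indeed, if $0<\lambda\le\lambda_0$, then $u$ has mean zero on each component of $M$, so it vanishes somewhere. Center the chart at a zero; by compactness, $\kappa$ can be chosen independently of the center. Theorem \ref{local} for $U$ and \eqref{eq:prod} then give $\HH^{n-1}(Z_u)\ge c(M)\ge c(M)\sqrt{\lambda/\lambda_0}$.

\end{document}
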